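\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hmargin={26mm,26mm},vmargin={30mm,35mm}]{geometry}
\usepackage{tikz}
\usepackage[compact,small]{titlesec}
\usepackage[colorlinks,allcolors={blue}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\Eh}{\mathcal{E}_h}
\newcommand{\Vh}{\mathcal{V}_h}
\newcommand{\Poly}[1]{\mathcal{P}^{#1}}
\newcommand{\Spl}{S^1_3}
\newcommand{\Nb}{N_{\rm b}}
\newcommand{\Ni}{N_{\rm i}}
\newcommand{\Ns}{N_{\rm s}}
\DeclareMathOperator{\GRAD}{\mathbf{grad}}
\DeclareMathOperator{\ROT}{rot}
\DeclareMathOperator{\VROT}{\mathbf{rot}}
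\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\card}{card}

\begin{document}

\title{Spurious cohomology of conforming Stokes and BGG Hessian complexes and the failure of the dimension conjecture for $C^1$ cubic splines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We disprove the conjectured dimension formula for $C^1$ piecewise cubic functions on planar triangulations, a problem that goes back to Strang and Schumaker. The counterexample has $21$ vertices with integer coordinates, none of them singular, and its spline space has dimension $47$ instead of $46$. Equivalently, the conforming Hessian complex starting from $C^1$ cubics is not exact on this mesh. We further show that the excess dimension can be proportional to the number of elements, that it also occurs on meshes without degenerate edges, and that no sum of local geometric contributions gives the correct dimension on all meshes. Finally, we exhibit a mesh with $36$ vertices on which $C^1$ cubics cannot interpolate arbitrary vertex values, which answers a second long-standing question in the negative.
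\end{abstract}

\section{Introduction}\label{sec:introduction}

In this work, we show that the conjectured formula for the dimension of the space of $C^1$ piecewise cubic functions on a triangulation is false, and that it cannot be repaired by local correction terms. The question comes from the conforming approximation of Kirchhoff--Love plates, and is equivalent to the exactness of a discrete Hessian complex.
\smallskip

Let $\Omega\subset\Real^2$ be a simple polygon, and write $H_\ell(\Omega)$ for the Sobolev space of order $\ell$. The Bernstein--Gelfand--Gelfand (BGG) construction \cite{Arnold.Hu,Cap.Hu} links the Stokes and Hessian complexes
\begin{equation}\label{eq:continuous}
  \begin{aligned}
    &\text{Stokes:}&\quad& H_2(\Omega)\xrightarrow{\ \GRAD\ } H_1(\Omega)^2\xrightarrow{\ \ROT\ } L^2(\Omega)\longrightarrow 0,\\
    &\text{Hessian:}&& H_2(\Omega)\xrightarrow{\ \nabla^2\ } \boldsymbol H_{\VROT}(\Omega,\mathbb S)\xrightarrow{\ \VROT\ } L^2(\Omega)^2\longrightarrow 0.
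  \end{aligned}
\end{equation}
Here $\ROT\boldsymbol v=\partial_1v_2-\partial_2v_1$, the operator $\VROT$ acts row-wise, and $\boldsymbol H_{\VROT}(\Omega,\mathbb S)$ consists of the square-integrable symmetric matrix fields with square-integrable $\VROT$. Both sequences are exact. Di Pietro, Droniou, Hu and Leroy \cite{DDHL1,DDHL2} recently constructed and analysed fully discrete versions of \eqref{eq:continuous}, which have the correct cohomology on every polygonal mesh and whose lowest-order member reproduces cubic deflections. On a triangular mesh $\Th$, one can ask whether ordinary piecewise polynomials of the same degree already give an exact Hessian complex. The first space is then
\[
\Spl(\Th):=\{q\in C^1(\overline\Omega)\,:\,q_{|T}\text{ is a polynomial of degree}\le3\text{ for all }T\in\Th\}.
\]
Denote by $\Nb$ and $\Ni$ the numbers of boundary and interior vertices. Denote by $\Ns$ the number of \emph{singular} vertices, that is, interior vertices whose edges lie on only two lines. As we check in Section \ref{sec:complexes}, exactness holds if and only if
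\begin{equation}\label{eq:conjecture}
  \dim\Spl(\Th)=3\Nb+2\Ni+1+\Ns.
\end{equation}

The problem of counting $C^1$ piecewise polynomials was raised by Strang \cite{Strang}. It was solved on all triangulations by Morgan and Scott \cite{Morgan.Scott} for degrees $\ge5$, and by Alfeld, Piper and Schumaker \cite{APS} for degree $4$. In these cases, the geometry only enters through $\Ns$. For degree $2$, the Morgan--Scott triangulation shows that the dependence on the geometry is more subtle; see \cite[Chapter 9]{Lai.Schumaker}. For degree $3$, Schumaker \cite{Schumaker} proved that the right-hand side of \eqref{eq:conjecture} is a lower bound, and Billera \cite{Billera}, using a result of Whiteley \cite{Whiteley}, proved equality for generic positions of the vertices. Equality on \emph{every} triangulation is one of the best known conjectures on multivariate splines \cite{Alfeld,Lai.Schumaker,Schenck}. It is the case $r=1$ of the conjecture that Schumaker's bound is attained by $C^r$ splines of degree $2r+1$. Counterexamples to the latter were found in \cite{Yuan.Stillman,SSY} for higher smoothness, but they do not cover $r=1$. A companion question asks whether $\Spl(\Th)$ can always interpolate arbitrary values at the vertices \cite{Alfeld,Nurnberger.Zeilfelder}. We are not aware of a previous answer to either question, although this account may miss very recent preprints.
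\smallskip

Our first main contribution is a counterexample to \eqref{eq:conjecture} (Theorem \ref{th:counterexample}). It is a subdivision of a triangle into $37$ triangles, and its verification rests on seven linear identities between integer vectors. Inserting it into the elements of any mesh produces one spurious cohomology class per element (Corollary \ref{cor:refinement}).

Our second main contribution is to rule out two natural ways of amending the conjecture. The formula also fails on meshes without degenerate edges (Theorem \ref{th:nondegenerate}). Moreover, whatever radius is fixed, the dimension is not a sum of contributions determined by the geometry of the vertex patches of that radius (Theorem \ref{th:nonlocal}). The same construction gives a negative answer to the interpolation question (Theorem \ref{th:interpolation}).

The proofs start from the classical smoothness conditions \cite{Lai.Schumaker}, written with blossoms \cite{Ramshaw} in homogeneous coordinates. Following Whiteley's analogy between splines and frameworks \cite{Whiteley}, we regard a linear dependence between these conditions as a self-stress. We then look for dependences that change sign under the reflections of a symmetric mesh. Separating symmetry types is a familiar device in rigidity theory \cite{Fowler.Guest}. It is effective here because a triangle bisected by a symmetry axis satisfies its own equation automatically, and our meshes contain many such triangles.
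\smallskip

The paper is structured in the following way. Section \ref{sec:complexes} relates \eqref{eq:conjecture} to the cohomology of the discrete complexes. Section \ref{sec:setting} describes the dependences between smoothness conditions and introduces the symmetric meshes. The results on the dimension are stated and proved in Section \ref{sec:failure}, and interpolation is treated in Section \ref{sec:interpolation}. Appendix \ref{app:notation} lists the main notation.

\section{The conforming Stokes and Hessian complexes}\label{sec:complexes}

Throughout the paper, a \emph{mesh} $\Th$ is a conforming triangulation of a simple polygon $\Omega$. Its edges and vertices are collected in $\Eh$ and $\Vh$. By Euler's formula,
\begin{equation}\label{eq:euler}
  \card\Th=\Nb+2\Ni-2,\qquad \card\Eh=2\Nb+3\Ni-3,
\end{equation}
and $\Nb+3\Ni-3$ edges are interior. We define the \emph{defect} of the mesh by
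\begin{equation}\label{eq:defect}
  \delta(\Th):=\dim\Spl(\Th)-(3\Nb+2\Ni+1+\Ns).
\end{equation}
Let $\Poly{\ell}(\Th)$ be the space of piecewise polynomials of degree $\le\ell$, let $\Poly{\ell}_{\rm c}(\Th)$ be its subspace of continuous functions, and set $\boldsymbol\Sigma(\Th):=\Poly{1}(\Th)^{2\times2}\cap\boldsymbol H_{\VROT}(\Omega,\mathbb S)$. The conforming counterparts of \eqref{eq:continuous} are
\begin{align}
  \Spl(\Th)&\xrightarrow{\ \GRAD\ }\Poly{2}_{\rm c}(\Th)^2\xrightarrow{\ \ROT\ }\Poly{1}(\Th)\longrightarrow0,\label{eq:stokes}\\
  \Spl(\Th)&\xrightarrow{\ \nabla^2\ }\boldsymbol\Sigma(\Th)\xrightarrow{\ \VROT\ }\Poly{0}(\Th)^2\longrightarrow0.\label{eq:hessian}
\end{align}
Up to a rotation, the last two spaces in \eqref{eq:stokes} form the quadratic Scott--Vogelius pair, whose link with $C^1$ splines is classical \cite{Scott.Vogelius}.

\begin{proposition}[Cohomology of the conforming complexes]\label{prop:cohomology}
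  Both complexes are exact at their middle space. The range of $\ROT$ in \eqref{eq:stokes} has codimension $\Ns+\delta(\Th)$, and the range of $\VROT$ in \eqref{eq:hessian} has codimension $\delta(\Th)$.
\end{proposition}

\begin{proof}
  By exactness of \eqref{eq:continuous}, a discrete field in the kernel of the last operator has a potential in $H_2(\Omega)$. This potential is piecewise cubic, and therefore belongs to $\Spl(\Th)$. The kernels of $\ROT$ and $\VROT$ thus have dimensions $\dim\Spl(\Th)-1$ and $\dim\Spl(\Th)-3$. Since $\dim\Poly{2}_{\rm c}(\Th)^2=6\Nb+8\Ni-6$, the rank of $\ROT$ is $3\card\Th-\Ns-\delta(\Th)$.

  A piecewise affine symmetric field belongs to $\boldsymbol\Sigma(\Th)$ if and only if, at both endpoints of each interior edge $E$, its jump is a multiple of $\boldsymbol n_E\otimes\boldsymbol n_E$, with $\boldsymbol n_E$ normal to $E$. These conditions decouple vertex by vertex. At a boundary vertex with $d$ edges, they leave $3+(d-2)$ parameters. At an interior vertex with $d$ edges, the jumps must add up to zero, which leaves $3+d-\rho$ parameters, where $\rho$ is the dimension of the span of the matrices $\boldsymbol n_E\otimes\boldsymbol n_E$. We have $\rho=2$ at a singular vertex and $\rho=3$ otherwise. Hence $\dim\boldsymbol\Sigma(\Th)=2\card\Eh+\Nb+\Ns$, and \eqref{eq:euler} shows that the rank of $\VROT$ is $2\card\Th-\delta(\Th)$.
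\end{proof}

\section{Discrete setting}\label{sec:setting}

\subsection{Weights and resultants}\label{sec:weights}

A vector $(x,y,z)\in\Real^3$ with $z>0$ represents the point $(x/z,y/z)$ of the plane. We fix one representative for each vertex and denote it by the same letter as the vertex. Linear combinations of vertices are always taken in $\Real^3$. For a triangle $T=UVW$, we set $D_T:=|\det(U,V,W)|$.

Let $UV$ be an interior edge, shared by $T=UVW$ and $\tilde T=UV\tilde W$. As $W$ and $\tilde W$ lie on opposite sides of this edge, the form $\det(U,V,\cdot)$ vanishes on $W/D_T+\tilde W/D_{\tilde T}$. There are therefore unique coefficients $\alpha_{UV}$, $\alpha_{VU}$ such that
\begin{equation}\label{eq:alpha}
  \frac{W}{D_T}+\frac{\tilde W}{D_{\tilde T}}=\alpha_{UV}\,U+\alpha_{VU}\,V.
\end{equation}
Applying $\det(W,V,\cdot)$ shows that $\alpha_{UV}=0$ if and only if the points $W$, $V$, $\tilde W$ are aligned. As in \cite{APS}, the edge is called \emph{degenerate} if such an alignment occurs at one of its endpoints, that is, if $\alpha_{UV}\alpha_{VU}=0$. A singular vertex has exactly four edges, all of them degenerate.

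A \emph{weight} is a family of real numbers $c=(c_E)_{E\in\Eh}$ that vanishes on boundary edges and satisfies
\begin{equation}\label{eq:triangle}
  c_{UV}+c_{VW}+c_{WU}=0\qquad\text{for all }UVW\in\Th.
\end{equation}
Edges are not oriented, so that $c_{UV}=c_{VU}$. The \emph{resultant} of $c$ at $U\in\Vh$ is the vector
\begin{equation}\label{eq:resultant}
  F_U(c):=\sum_{V}c_{UV}\,\alpha_{UV}\,V\in\Real^3,
\end{equation}
where the sum runs over the interior edges $UV$. A weight is \emph{balanced} if all its resultants vanish, and we denote by $K(\Th)$ the space of balanced weights. Multiplying the representative of $U$ by $\mu>0$ multiplies $F_U(c)$ by $\mu^{-2}$ and leaves the other resultants unchanged, so $K(\Th)$ does not depend on the representatives. It is also invariant under affine bijections of the plane, which act linearly on $\Real^3$.

\begin{lemma}[Dependences between the smoothness conditions]\label{lem:dimension}
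  For every mesh, it holds
  \begin{equation}\label{eq:dimension}
    \dim\Spl(\Th)=3\Nb+2\Ni+1+\dim K(\Th),
  \end{equation}
  that is, $\delta(\Th)=\dim K(\Th)-\Ns$. Moreover, if a weight satisfies $F_U(c)=\lambda_UU$ with $\lambda_U\in\Real$ for all $U\in\Vh$, then
  \begin{equation}\label{eq:value.relation}
    \sum_{U\in\Vh}\lambda_U\,z_U^3\,q(U)=0\qquad\forall q\in\Spl(\Th),
  \end{equation}
  where $z_U$ is the third component of the representative of $U$.
\end{lemma}

\begin{proof}
  Let $q\in\Poly{3}(\Th)$. For $T\in\Th$, let $b_T$ be the symmetric trilinear form on $\Real^3$ such that $b_T(X,X,X)=z^3q_{|T}(x/z,y/z)$ for $X=(x,y,z)$. The differential of this cubic form at $X$ is $3b_T(X,X,\cdot)$. Hence, $q$ is $C^1$ across the common edge $UV$ of $T$ and $\tilde T$ if and only if $b_T(X,X,\cdot)=b_{\tilde T}(X,X,\cdot)$ for all $X$ in the span of $U$ and $V$. This amounts to
  \begin{equation}\label{eq:C1}
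    b_T(U,U,\cdot)=b_{\tilde T}(U,U,\cdot),\qquad b_T(V,V,\cdot)=b_{\tilde T}(V,V,\cdot),\qquad b_T(U,V,\cdot)=b_{\tilde T}(U,V,\cdot).
  \end{equation}
  The first two conditions, imposed on all interior edges, say that the linear form $\ell_U:=b_T(U,U,\cdot)$ is the same for all the triangles $T$ containing $U$. For $T=UVW$, set $m_T:=b_T(U,V,W)/D_T$. Prescribing $\ell_U$, $\ell_V$, $\ell_W$ and $m_T$ is the same as prescribing the ten components of $b_T$ in the basis $(U,V,W)$, so these data are free and determine $b_T$.

  The two linear forms in the last condition of \eqref{eq:C1} already agree on $U$ and on $V$, where they take the values $\ell_U(V)$ and $\ell_V(U)$. They coincide if and only if they agree on $\tilde W/D_{\tilde T}$, which by \eqref{eq:alpha} reads
  \begin{equation}\label{eq:edge.condition}
    \alpha_{UV}\,\ell_U(V)+\alpha_{VU}\,\ell_V(U)-m_T-m_{\tilde T}=0.
  \end{equation}
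  Thus, $\Spl(\Th)$ is isomorphic to the solution space of a linear system with $3\card\Vh+\card\Th$ unknowns and one equation per interior edge. By \eqref{eq:euler}, the number of unknowns exceeds the number of equations by $3\Nb+2\Ni+1$. The combination of the left-hand sides of \eqref{eq:edge.condition} with multipliers $c_E$ is
  \[
  \sum_{U\in\Vh}\ell_U\big(F_U(c)\big)-\sum_{T\in\Th}m_T\sum_{E\subset\partial T}c_E.
  \]
  It vanishes for all values of the unknowns exactly when $c\in K(\Th)$, which proves \eqref{eq:dimension}. For any weight and any $q\in\Spl(\Th)$, the same combination gives $\sum_U\ell_U(F_U(c))=0$. Since $\ell_U(U)=z_U^3q(U)$, \eqref{eq:value.relation} follows.
\end{proof}

\begin{lemma}[Splitting a triangle]\label{lem:split}
  Let $\tilde{\mathcal T}_h$ be obtained from $\Th$ by joining an interior point of $T\in\Th$ to the vertices of $T$. Then, extension by zero is an isomorphism from $\{c\in K(\Th)\,:\,c_E=0\text{ for all }E\subset\partial T\}$ onto $K(\tilde{\mathcal T}_h)$.
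\end{lemma}

\begin{proof}
  Call $X$ the new vertex. The three vertices $U$ of $T$ are not aligned, so they are linearly independent and the coefficients $\alpha_{XU}$ are nonzero. The equation $F_X(c)=0$ therefore forces $c$ to vanish on the new edges and then, by \eqref{eq:triangle}, on the sides of $T$. The coefficients of all the other edges are the same in both meshes.
\end{proof}

\subsection{Symmetric bands}\label{sec:bands}

Let $n\ge3$ be an integer, and take $a,b>0$ such that $ab=4\cos^2(\pi/n)$. For $X=(x,y,z)$, set
\begin{equation}\label{eq:reflections}
  X':=(x+ay,\,-y,\,z),\qquad X'':=(-x,\,y+bx,\,z).
\end{equation}
In the plane, these two maps fix the $x$-axis and the $y$-axis, respectively. They are orthogonal reflections for the Euclidean structure with quadratic form $bx^2+abxy+ay^2$, for which the positive quadrant is a sector of angle $\pi/n$. They consequently generate a dihedral group $G$ of order $2n$, and the images of the quadrant under $G$ tile the plane. We always represent the image of a vertex $U$ under $g\in G$ by the vector $gU$.

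Take points $A$, $P$, $R$ on the positive $x$-axis, points $B$, $Q$ on the positive $y$-axis, and a point $C$ in the open quadrant. Consider the triangles
\begin{gather}
  ABA'',\quad ABC,\quad ACC',\quad BCC'',\label{eq:first.four}\\
  PCC',\quad QCC'',\quad PQC,\quad PQR,\quad QRR''.\label{eq:last.five}
\end{gather}
For a point $X$, write $X_x$ and $X_y$ for the midpoints of the segments $XX'$ and $XX''$, which lie on the $x$-axis and the $y$-axis. The images under $G$ of the nine triangles are said to form an \emph{outward band} if $C$ is interior to the quadrilateral $ABQP$ and if the distance to the origin strictly increases along each of the lists
\begin{equation}\label{eq:order}
  (A,\ C_x,\ P,\ R)\qquad\text{and}\qquad(A_y,\ B,\ C_y,\ Q,\ R_y).
\end{equation}
An \emph{inward band} is defined in the same way, with distances that strictly decrease. Figure \ref{fig:band} shows an outward band.

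A band is a conforming triangulation of the annulus between the two convex $n$-gons with vertex sets $GA$ and $GR$. Indeed, the segments $AB$, $PQ$ and $RQ$ cut the part of the quadrant between $AA_y$ and $RR_y$ into three triangles and the convex quadrilateral $ABQP$. Joining $C$ to $A$, $B$, $C_y$, $Q$, $P$ and $C_x$ cuts this quadrilateral into six triangles. The nine resulting pieces are the intersections of \eqref{eq:first.four}--\eqref{eq:last.five} with the quadrant, and each piece that has a midpoint among its vertices merges with its mirror image into a triangle of the band. For an outward band, we call \emph{hole} the polygon with vertex set $GA$.

\begin{figure}\centering
  \begin{tikzpicture}[scale=1.45]
    \foreach \r in {90,210,330}{
      \foreach \s in {-1,1}{
        \draw[gray] (\r:0.6)--({\r+120*(\s)}:0.6);
        \draw[gray] ({\r-30*(\s)}:1.15)--({\r+30*(\s)}:1.15)--({\r+90*(\s)}:1.15);
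        \draw[gray] (\r:1.9)--(\r:4.1)--({\r+120*(\s)}:4.1);
        \draw[thick] (\r:0.6)--({\r+60*(\s)}:0.65)--({\r+30*(\s)}:1.15)--cycle;
        \draw[thick] (\r:1.9)--({\r+60*(\s)}:1.55)--({\r+30*(\s)}:1.15)--cycle;
        \draw[thick] ({\r+60*(\s)}:1.55)--(\r:4.1);
      }
    }
    \begin{scope}[every node/.style={circle,fill=white,inner sep=0.4pt,font=\scriptsize}]
      \node at (90:0.6) {$A$};
      \node at (-30:0.6) {$A''$};
      \node at (30:0.65) {$B$};
      \node at (60:1.15) {$C$};
      \node at (120:1.15) {$C'$};
      \node at (0:1.15) {$C''$};
      \node at (90:1.9) {$P$};
      \node at (30:1.55) {$Q$};
      \node at (150:1.55) {$Q'$};
      \node at (90:4.1) {$R$};
      \node at (-30:4.1) {$R''$};
    \end{scope}
  \end{tikzpicture}
  \caption{An outward band with $n=3$, together with its hole. The $x$-axis passes through $A,P,R$ and the $y$-axis through $B,Q$. Odd weights vanish on the thin edges. The mesh of Theorem \ref{th:counterexample} has this connectivity, but the picture is not to scale.}\label{fig:band}
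\end{figure}

\subsection{Odd weights}\label{sec:odd}

Consider a mesh containing a band. An \emph{odd weight} on the band is a weight that vanishes outside the band and satisfies $c_{gE}=\det(g)\,c_E$ for all $g\in G$ and all edges $E$ of the band. It vanishes on $AA''$, $CC'$, $CC''$, $PR$ and $RR''$, since each of these edges is mapped onto itself by a reflection. It is thus described by its values on the seven edges
\begin{equation}\label{eq:seven}
  AB,\quad AC,\quad BC,\quad PC,\quad QC,\quad PQ,\quad QR.
\end{equation}
Condition \eqref{eq:triangle} is automatic on a triangle that is its own mirror image. The only constraints on the seven values are therefore
\begin{equation}\label{eq:odd.constraints}
  c_{AB}+c_{AC}+c_{BC}=0,\qquad c_{PC}+c_{QC}+c_{PQ}=0,\qquad c_{PQ}+c_{QR}=0.
\end{equation}

The coefficients \eqref{eq:alpha} inside the band are invariant under $G$, so $F_{gU}(c)=\det(g)\,gF_U(c)$. Let $F_U^+$ be the part of the sum \eqref{eq:resultant} that comes from the edges \eqref{eq:seven}. Then $F_C=F_C^+$ and, denoting by $x(\cdot)$ and $y(\cdot)$ the first two components of a vector,
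\begin{equation}\label{eq:axis}
  \begin{aligned}
    F_U&=F_U^+-(F_U^+)'=y(F_U^+)\,(-a,2,0)&&\text{for }U\in\{A,P,R\},\\
    F_U&=F_U^+-(F_U^+)''=x(F_U^+)\,(2,-b,0)&&\text{for }U\in\{B,Q\}.
  \end{aligned}
\end{equation}
The next lemma shows that, near the hole, every balanced weight has to be odd.

\begin{lemma}[Propagation around the hole]\label{lem:propagation}
  Let $\Th$ contain an outward band whose hole is triangulated without additional vertices, and assume that $AB$ and $BC$ are not degenerate. Let $c^0$ be an odd weight on this band such that $c^0_{AB}\neq0$ and $F_A(c^0)=F_B(c^0)=0$. Then, there is a linear form $\lambda$ on $K(\Th)$ such that each $c\in K(\Th)$ coincides with $\lambda(c)c^0$ on the edges in the hole and on the sides of all the images under $G$ of the triangles \eqref{eq:first.four}.
\end{lemma}

\begin{proof}
  The neighbours $A$, $C$, $C''$, $A''$ of $B$ span $\Real^3$, and the corresponding coefficients in $F_B$ are nonzero. The equation $F_B(c)=0$ thus determines $c$ on the four edges at $B$ up to a factor: $c=\lambda_Bc^0$ on these edges. By \eqref{eq:triangle}, this equality extends to the sides of the quadrilateral $ACC''A''$. The same holds around every point of $GB$, with its own factor.

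  In particular, $c$ vanishes on the sides of the hole. A triangulation of a polygon by diagonals always contains a triangle with at least two sides on the boundary. Removing such triangles one at a time and using \eqref{eq:triangle}, we find that $c$ vanishes on all the diagonals.

  Set $Y:=F_A^+(c^0)=c^0_{AB}\alpha_{AB}B+c^0_{AC}\alpha_{AC}C$. This vector is nonzero, and $Y'=Y$ because $F_A(c^0)=0$. The equation $F_A(c)=0$ now reads $\lambda_BY-\lambda_{B'}Y'=0$, whence $\lambda_B=\lambda_{B'}$. Repeating the argument at each point of $GA$ shows that all the factors are equal. Finally, \eqref{eq:triangle} gives $c=0$ on the images of $CC'$.
\end{proof}

\section{Failure of the dimension formula}\label{sec:failure}

\subsection{Main results}

Theorem \ref{th:counterexample} and Corollary \ref{cor:refinement} below are proved in Section \ref{sec:proof.counterexample}. Theorems \ref{th:nondegenerate} and \ref{th:nonlocal} are proved in Section \ref{sec:proof.nonlocal}, after some preliminary results on bands.

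\begin{theorem}[Counterexample]\label{th:counterexample}
  Take $n=3$ and $a=b=1$, so that $G$ is generated by $(x,y)\mapsto(x+y,-y)$ and $(x,y)\mapsto(-x,x+y)$. The points with Cartesian coordinates
  \begin{equation}\label{eq:cartesian}
    \begin{aligned}
      A&=(165,0),& B&=(0,960),& C&=(44,968),\\
      P&=(1980,0),& Q&=(0,1760),& R&=(15840,0)
    \end{aligned}
  \end{equation}
  define an outward band. Together with its triangular hole, it forms a mesh $\mathcal T_\star$ of a triangle with $37$ elements, $\Nb=3$, $\Ni=18$ and $\Ns=0$. It holds
  \[
  \dim\Spl(\mathcal T_\star)=47,\qquad\text{whereas}\qquad3\Nb+2\Ni+1+\Ns=46.
  \]
\end{theorem}

\begin{corollary}[Defect proportional to the number of elements]\label{cor:refinement}
  Let $\Th$ be any mesh, and let $\tilde{\mathcal T}_h$ be obtained by replacing each element with an affine copy of $\mathcal T_\star$. Then $\tilde{\mathcal T}_h$ has no singular vertex, and
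  \[
  \delta(\tilde{\mathcal T}_h)=\card\Th=\tfrac1{37}\card\tilde{\mathcal T}_h.
  \]
  On $\tilde{\mathcal T}_h$, the last cohomology spaces of \eqref{eq:stokes} and \eqref{eq:hessian} both have dimension $\card\Th$.
\end{corollary}

\begin{remark}[Mixed finite elements]
  Rotating the fields turns $\ROT$ and $\VROT$ into divergences. On the meshes of Corollary \ref{cor:refinement}, the quadratic Scott--Vogelius pair therefore has spurious pressures, although no vertex is singular and no boundary condition is imposed. Likewise, some piecewise constant loads are not the divergence of any piecewise affine symmetric stress with continuous tractions. These meshes form a shape-regular family whenever the original ones do.
\end{remark}

Some edges of $\mathcal T_\star$ are degenerate, but this is not the cause of the defect.

\begin{theorem}[Counterexamples without degenerate edges]\label{th:nondegenerate}
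  For every sufficiently large $n$, there is a mesh of a convex $n$-gon with $13n+1$ vertices that has no degenerate edge and satisfies $\delta(\Th)\ge1$.
\end{theorem}

For an integer $r\ge1$ and $V\in\Vh$, let $\mathcal N_r(V)$ be the set of triangles all of whose vertices can be joined to $V$ by at most $r$ edges. The triangles are regarded as subsets of the plane, so this patch carries all the local geometric information. The right-hand side of \eqref{eq:conjecture} is a constant plus a sum of functions of the patches $\mathcal N_1(V)$.

\begin{theorem}[No local dimension formula]\label{th:nonlocal}
  For every $r\ge1$, there is a convex polygon $\Omega$ for which no constant $\Phi_0$ and no real-valued function $\Phi$ satisfy
  \begin{equation}\label{eq:local.formula}
    \dim\Spl(\Th)=\Phi_0+\sum_{V\in\Vh}\Phi\big(V,\mathcal N_r(V)\big)\qquad\text{for all meshes $\Th$ of $\Omega$}.
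  \end{equation}
\end{theorem}

\begin{remark}[Scope of the results]
  We do not claim that $21$ is the smallest number of vertices in a counterexample. Our meshes have thin triangles, and several of their vertices lie on each symmetry axis. The results do not decide whether \eqref{eq:conjecture} holds under strong angle conditions, or when no three vertices are aligned.
\end{remark}

\subsection{Proof of Theorem \ref{th:counterexample} and Corollary \ref{cor:refinement}}\label{sec:proof.counterexample}

\begin{proof}[Proof of Theorem \ref{th:counterexample}]
  i) \emph{The mesh}. Along the two lists \eqref{eq:order}, the nonzero coordinates are
  \[
  165<528<1980<15840\qquad\text{and}\qquad 82.5<960<990<1760<7920.
  \]
  The point $C$ is interior to $ABQP$ since $\frac{44}{165}+\frac{968}{960}>1>\frac{44}{1980}+\frac{968}{1760}$. We thus have an outward band. The orbit of $C$ has six points and the other five orbits have three points each, which gives $21$ vertices and, by \eqref{eq:euler}, $37$ triangles.
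  \medskip

  \noindent ii) \emph{The coefficients}. After dividing the coordinates \eqref{eq:cartesian} by $1980$, we can use the representatives
  \[
  \begin{aligned}
    A&=(1,0,12),& B&=(0,16,33),& C&=(1,22,45),\\
    P&=(1,0,1),& Q&=(0,8,9),& R&=(8,0,1).
  \end{aligned}
  \]
  By \eqref{eq:reflections}, $A''=(-1,1,12)$, $C'=(23,-22,45)$, $C''=(-1,23,45)$ and $R''=(-8,8,1)$. Table \ref{tab:example} gives the determinants $D_T$ and the relations \eqref{eq:alpha} for the seven edges \eqref{eq:seven}. For instance, its first relation means that $\alpha_{AB}=17/7722$ and $\alpha_{BA}=55/7722$.

  \begin{table}\centering
    \begin{tabular}{cccccccccc}
      \toprule
      $T$ & $ABA''$ & $ABC$ & $ACC'$ & $BCC''$ & $PCC'$ & $QCC''$ & $PQC$ & $PQR$ & $QRR''$\\
      \midrule
      $D_T$ & $351$ & $198$ & $4356$ & $45$ & $1452$ & $315$ & $154$ & $56$ & $448$\\
      \bottomrule
    \end{tabular}
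    \bigskip

    \begin{tabular}{crr@{${}={}$}l}
      \toprule
      Edge & $M$ & \multicolumn{2}{c}{Relation \eqref{eq:alpha} multiplied by $M$}\\
      \midrule
      $AB$ & $7722$ & $22A''+39C$ & $17A+55B$\\
      $AC$ & $4356$ & $22B+C'$ & $8A+15C$\\
      $BC$ & $990$ & $5A+22C''$ & $55B-17C$\\
      $PC$ & $10164$ & $66Q+7C'$ & $144P+17C$\\
      $QC$ & $6930$ & $45P+22C''$ & $23C$\\
      $PQ$ & $616$ & $4C+11R$ & $92P+11Q$\\
      $QR$ & $448$ & $8P+R''$ & $Q$\\
      \bottomrule
    \end{tabular}
    \caption{Determinants and edge relations for the mesh $\mathcal T_\star$.}\label{tab:example}
  \end{table}

  The interior vertices $A$, $B$, $C$, $P$, $Q$ have $6$, $4$, $6$, $5$, $6$ edges, respectively, and $AB$ is not degenerate. Hence $\Ns=0$.
  \medskip

  \noindent iii) \emph{A balanced weight}. The values
  \begin{equation}\label{eq:certificate}
    \begin{gathered}
      c^0_{AB}=897,\qquad c^0_{AC}=-782,\qquad c^0_{BC}=-115,\\
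      c^0_{PC}=1610,\qquad c^0_{QC}=-1190,\qquad c^0_{PQ}=-420,\qquad c^0_{QR}=420
    \end{gathered}
  \end{equation}
  satisfy \eqref{eq:odd.constraints}, and thus define an odd weight $c^0$. Inserting them into \eqref{eq:resultant}, with the coefficients from Table \ref{tab:example}, we obtain
  \begin{align*}
    F_A^+&=\tfrac{391}{2178}\,(11B-8C)=\tfrac{391}{2178}\,(-8,0,3),\\
    F_B^+&=\tfrac{115}{18}\,(A-C)=\tfrac{115}{18}\,(0,-22,-33),\\
    F_P^+&=\tfrac{690}{121}\,(4C-11Q)=\tfrac{690}{121}\,(4,0,81),\\
    F_Q^+&=\tfrac{15}{16}\,(R-8P)=\tfrac{15}{16}\,(0,0,-7),\\
    F_R^+&=(0,0,0),\\
    F_C&=\tfrac{391}{2178}\,(-15A+11B+15P-22Q)=(0,0,0).
  \end{align*}
  By \eqref{eq:axis}, all the resultants vanish. Hence $c^0\in K(\mathcal T_\star)$, and Lemma \ref{lem:dimension} gives $\dim\Spl(\mathcal T_\star)\ge47$. This already contradicts \eqref{eq:conjecture}.
  \medskip

  \noindent iv) \emph{Uniqueness}. Let $c\in K(\mathcal T_\star)$. By Lemma \ref{lem:propagation}, after subtracting a multiple of $c^0$ we can assume that $c$ vanishes on the sides of all the images of the triangles \eqref{eq:first.four}. The following deductions apply in each of the six sectors. The equation at $C$ reduces to $c_{PC}\alpha_{CP}P+c_{QC}\alpha_{CQ}Q=0$, with $\alpha_{CP}\alpha_{CQ}\neq0$. Thus $c_{PC}=c_{QC}=0$, and $c_{PQ}=0$ by \eqref{eq:triangle}. The equation at $P$ then reduces to $c_{PR}\alpha_{PR}R=0$. The point $R$ differs from the midpoint $Q_x$ of $QQ'$, so $\alpha_{PR}\ne0$ and $c_{PR}=0$. Using \eqref{eq:triangle} twice more gives $c_{QR}=0$ and $c_{RR''}=0$. Therefore $c=0$, and $\dim K(\mathcal T_\star)=1$.
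\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:refinement}]
  Each copy of $\mathcal T_\star$ adds three edges at each of its corners, so no vertex of $\Th$ is singular in $\tilde{\mathcal T}_h$. The new vertices are not singular by Theorem \ref{th:counterexample}. The weight $c^0$ of each copy, extended by zero, is balanced on $\tilde{\mathcal T}_h$, and these weights have disjoint supports. They span $K(\tilde{\mathcal T}_h)$, because step iv) above only uses the triangles and the interior vertices of a copy. We conclude by Lemma \ref{lem:dimension} and Proposition \ref{prop:cohomology}.
\end{proof}

\subsection{Preliminary results on bands}\label{sec:preliminary}

We return to general $n$, $a$ and $b$, and consider points of the form
\begin{equation}\label{eq:heights}
  \begin{aligned}
    A&=(1,0,z_A),& B&=(0,1,z_B),& C&=(1,1,z_C),\\
    P&=(1,0,z_P),& Q&=(0,1,z_Q),& R&=(1,0,z_R).
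  \end{aligned}
\end{equation}
The third components will be called \emph{heights}. Up to their signs, the determinants of the triangles \eqref{eq:first.four}--\eqref{eq:last.five} are, in this order,
\begin{equation}\label{eq:d}
  \begin{aligned}
    d_1&=2z_A-bz_B,& d_2&=z_A+z_B-z_C,& d_3&=(2+a)z_A-2z_C,\\
    d_4&=(2+b)z_B-2z_C,& d_5&=2z_C-(2+a)z_P,& d_6&=2z_C-(2+b)z_Q,\\
    d_7&=z_C-z_P-z_Q,& d_8&=z_P-z_R,& d_9&=bz_Q-2z_R.
  \end{aligned}
\end{equation}
They satisfy
\begin{equation}\label{eq:d.relations}
  d_1+d_4=2d_2,\qquad d_6+d_9=2d_7+2d_8,\qquad az_P-2z_Q=2d_7-d_5.
\end{equation}
Assume that the heights are positive. The signs of $d_2$ and $d_7$ locate $C$ with respect to the lines $AB$ and $PQ$, and each of the other signs compares two consecutive points in \eqref{eq:order}. We find that the points define an outward band if all the $d_i$ are positive, and an inward band if they are all negative. Comparing the first two components in \eqref{eq:alpha} gives the coefficients in Table \ref{tab:coefficients}.

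\begin{table}\centering
  \begin{tabular}{ccc}
    \toprule
    Edge $UV$ & $\alpha_{UV}$ & $\alpha_{VU}$\\
    \midrule
    $AB$ & $1/d_2-1/d_1$ & $1/d_2+b/d_1$\\
    $AC$ & $(2+a)/d_3-1/d_2$ & $1/d_2-1/d_3$\\
    $BC$ & $(2+b)/d_4-1/d_2$ & $1/d_2-1/d_4$\\
    $PC$ & $(2+a)/d_5-1/d_7$ & $1/d_7-1/d_5$\\
    $QC$ & $(2+b)/d_6-1/d_7$ & $1/d_7-1/d_6$\\
    $PQ$ & $1/d_7+1/d_8$ & $1/d_7$\\
    $QR$ & $b/d_9$ & $1/d_8-1/d_9$\\
    \bottomrule
  \end{tabular}
  \caption{Coefficients of an outward band. For an inward band, all the entries change sign.}\label{tab:coefficients}
\end{table}

The first lemma only involves $A$, $B$, $C$ and the images of the four triangles \eqref{eq:first.four}. We set
\[
\phi:=\frac{1+2a}{2+a}.
\]

\begin{lemma}[Balancing the vertices $A$ and $B$]\label{lem:short}
  Assume that $d_1,\dots,d_4$ are all positive or all negative, and that
  \begin{equation}\label{eq:short.condition}
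    3d_3=2(2+a)d_2,\qquad d_1\neq d_4.
  \end{equation}
  Then, there is an odd weight supported on the images of $AB$, $AC$, $BC$ such that $c_{AB}\neq0$ and
  \[
  F_A=F_B=0,\qquad F_C=\phi A-B.
  \]
\end{lemma}

\begin{proof}
  Set $c_{AB}=-d_1$, $c_{BC}=d_4$ and $c_{AC}=d_1-d_4$. The first relation in \eqref{eq:d.relations} gives $1-d_1/d_2=d_4/d_2-1=-(d_1-d_4)/(2d_2)$. By Table \ref{tab:coefficients} and \eqref{eq:short.condition} we then have, up to a common sign,
  \begin{align*}
    x(F_B^+)&=-\frac{d_1}{d_2}-b+2+b-\frac{d_4}{d_2}=0,\\
    y(F_A^+)&=1-\frac{d_1}{d_2}+(d_1-d_4)\left(\frac{2+a}{d_3}-\frac1{d_2}\right)=(d_1-d_4)\left(\frac{2+a}{d_3}-\frac3{2d_2}\right)=0,\\
    F_C&=(d_1-d_4)\left(\frac1{d_2}-\frac1{d_3}\right)A+\left(\frac{d_4}{d_2}-1\right)B=\frac{d_1-d_4}{2d_2}\,(\phi A-B).
  \end{align*}
  It remains to rescale the weight and to use \eqref{eq:axis}.
\end{proof}

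We next choose the heights so that $C$, $P$ and $Q$ can be balanced as well. Given a parameter $t$, define successively
\begin{equation}\label{eq:parameters}
  \begin{aligned}
    e_6&:=2+b-2t(ab-1),& \zeta&:=\frac{at-1}{t(ab-1)(2at-1)},& \xi&:=1-\zeta e_6,\\
    e_5&:=\frac{\xi}{\xi+\phi\zeta(e_6-1)},& \eta&:=\frac{4+2a-3e_5}{3a},& \Delta&:=\frac{e_5}{2+a}+\frac{e_6}{2+b}-1,
  \end{aligned}
\end{equation}
and
\begin{equation}\label{eq:chosen.heights}
  \begin{aligned}
    z_C&:=\frac{(2+a)(2+b)}{4-ab}\,\Delta,& z_P&:=\frac{2z_C-e_5}{2+a},& z_Q&:=\frac{2z_C-e_6}{2+b},\\
    z_A&:=z_P+\eta,& z_B&:=z_Q+\phi\eta,& z_R&:=z_P-t.
  \end{aligned}
\end{equation}
Substituting into \eqref{eq:d}, and using \eqref{eq:d.relations} for $d_1$ and $d_9$, we get
\begin{equation}\label{eq:chosen.d}
  \begin{gathered}
    d_1=2d_2-d_4,\quad d_2=(1+\phi)\eta-1,\quad d_3=(2+a)\eta-e_5,\quad d_4=(2+b)\phi\eta-e_6,\\
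    d_5=e_5,\quad d_6=e_6,\quad d_7=1,\quad d_8=t,\quad d_9=b(2at-1).
  \end{gathered}
\end{equation}

\begin{lemma}[A band with resultants on one polygon only]\label{lem:long}
  Assume that the quantities \eqref{eq:parameters} are well defined, and that the numbers \eqref{eq:chosen.d} satisfy
  \begin{equation}\label{eq:inequalities}
    0<d_4<d_2<d_3,\qquad 2<d_5<2+a,\qquad 1<d_6<2+b,\qquad 0<d_8<d_9,\qquad\zeta\neq0.
  \end{equation}
  Assume also that the six numbers \eqref{eq:chosen.heights} are nonzero and have the same sign, and multiply them by any constant $\nu$ of that sign. Then, the points \eqref{eq:heights} define a band, which is outward if $\nu>0$ and inward if $\nu<0$. No edge interior to this band is degenerate. The band carries an odd weight such that $c_{AB}\neq0$, the resultants at $A$, $B$, $C$, $P$, $Q$ vanish, and $F_R=(-a,2,0)$.
\end{lemma}

\begin{proof}
  By \eqref{eq:inequalities}, all the numbers \eqref{eq:chosen.d} are positive and $d_1>d_2>d_4$. The first assertion follows. Multiplying the heights by $\nu$ multiplies all the entries of Table \ref{tab:coefficients} by the same factor and preserves linear relations between the vertices, so we may compute with the values \eqref{eq:chosen.d}.
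  \medskip

  \noindent i) \emph{Non-degeneracy}. The definition of $\eta$ is equivalent to $3d_3=2(2+a)d_2$, so \eqref{eq:short.condition} holds. Together with \eqref{eq:inequalities}, this shows that no entry of Table \ref{tab:coefficients} vanishes. The edges $CC'$ and $CC''$ are not degenerate, since the two opposite vertices lie on an axis and the endpoints do not. The edge $PR$ is degenerate only if $Q+Q'=(a,0,2z_Q)$ is proportional to $P$ or to $R$. This is excluded by $az_R-2z_Q<az_P-2z_Q=2-d_5<0$.
  \medskip

  \noindent ii) \emph{The weight}. Consider the odd weight that vanishes on $AB$, $AC$, $BC$ and takes the values
  \[
  c_{PC}=\xi,\qquad c_{QC}=\zeta e_6,\qquad c_{PQ}=-1,\qquad c_{QR}=1.
  \]
  These satisfy \eqref{eq:odd.constraints}. From \eqref{eq:parameters}, we have $\xi/e_5=\xi+\phi\zeta(e_6-1)$ and $ae_6-1-2a=-(ab-1)(2at-1)$. Table \ref{tab:coefficients} then gives
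  \begin{align*}
    x(F_Q^+)&=\zeta(2+b-e_6)-1+\frac1{2at-1}=\frac{2(at-1)}{2at-1}-1+\frac1{2at-1}=0,\\
    y(F_P^+)&=(1+a)\xi+(1+2a)\zeta(e_6-1)-1-\frac1t=a-\frac1t+\zeta(ae_6-1-2a)=0,\\
    y(F_R^+)&=\frac1{d_8}-\frac1{d_9}\neq0,\\
    F_C&=\left(\xi-\frac\xi{e_5}\right)P+\zeta(e_6-1)Q=-\zeta(e_6-1)\,(\phi P-Q).
  \end{align*}
  By \eqref{eq:chosen.heights}, $\phi P-Q=\phi A-B$. Since $\zeta(e_6-1)\neq0$, we can cancel $F_C$ by adding a nonzero multiple of the weight of Lemma \ref{lem:short}, without changing the other resultants. Rescaling the sum completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{th:nondegenerate} and \ref{th:nonlocal}}\label{sec:proof.nonlocal}

\begin{proof}[Proof of Theorem \ref{th:nondegenerate}]
  Take $a=10$ and $b=\frac25\cos^2(\pi/n)$, so that $\phi=\frac74$. We use the two values $t=\frac2{25}$ and $t=\frac1{12}$. The quantities \eqref{eq:parameters} and \eqref{eq:chosen.d} are rational functions of $b$, and Table \ref{tab:limits} lists their values at $b=\frac25$, which are their limits as $n\to\infty$. In both cases, the limits satisfy the strict conditions \eqref{eq:inequalities}. These conditions therefore hold for all large $n$.

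  \begin{table}\centering
    \renewcommand{\arraystretch}{1.5}
    \begin{tabular}{cccccccccccc}
      \toprule
      $t=d_8$ & $\zeta$ & $\xi$ & $\eta$ & $d_1$ & $d_2$ & $d_3$ & $d_4$ & $d_5$ & $d_6$ & $d_9$ & $\Delta$\\
      \midrule
      $\frac2{25}$ & $-\frac{25}{18}$ & $\frac{11}3$ & $\frac{56}{103}$ & $\frac{1614}{2575}$ & $\frac{51}{103}$ & $\frac{408}{103}$ & $\frac{936}{2575}$ & $\frac{264}{103}$ & $\frac{48}{25}$ & $\frac6{25}$ & $\frac7{515}$\\
      $\frac1{12}$ & $-1$ & $\frac{29}{10}$ & $\frac{154}{265}$ & $\frac{1737}{2650}$ & $\frac{317}{530}$ & $\frac{1268}{265}$ & $\frac{1433}{2650}$ & $\frac{116}{53}$ & $\frac{19}{10}$ & $\frac4{15}$ & $-\frac{11}{424}$\\
      \bottomrule
    \end{tabular}
    \caption{Values of \eqref{eq:parameters} and \eqref{eq:chosen.d} for $a=10$ and $b=\frac25$.}\label{tab:limits}
  \end{table}

  As $4-ab=4\sin^2(\pi/n)$ tends to $0$ from above, the six numbers \eqref{eq:chosen.heights} all tend to $+\infty$ for the first value of $t$, and to $-\infty$ for the second. For large $n$, Lemma \ref{lem:long} thus provides an outward band and an inward band. We choose the two constants $\nu$ so that the bands have the same point $R$. The first band then lies inside the polygon with vertex set $GR$, the second lies outside, and they share the sides of this polygon.

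  Both weights of Lemma \ref{lem:long} vanish on the shared sides, have the same resultants on $GR$, and have zero resultants elsewhere. Their difference $c^0$ is therefore a nonzero balanced weight, however the hole of the outward band is triangulated.

  Let us fill the hole by joining its vertices to the origin. Each band has $7n$ vertices, so the mesh has $13n+1$ vertices. The edges interior to either band are not degenerate by Lemma \ref{lem:long}. A side of the hole, or a side shared by the two bands, is not degenerate because its opposite vertices lie on a symmetry axis and its endpoints do not. The edges through the origin are not degenerate for $n\ge5$, since the hole is an affine image of a regular $n$-gon. In particular $\Ns=0$, and Lemma \ref{lem:dimension} gives $\delta(\Th)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nonlocal}]
  We keep the two bands and the weight $c^0$ of the previous proof, with $n>4r+3$, but fill the hole differently. The letters $A$, $B$, $C$ refer to the outward band. Number the vertices of the hole cyclically as $A_j$, $j\in\mathbb Z/n\mathbb Z$, with $A_0=A$, and triangulate the hole by the diagonals of the zigzag path $A_1,A_{-1},A_2,A_{-2},\dots$. Call $\mathcal T^0$ the resulting mesh, and $\Omega$ the convex polygon that it covers.

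  Let $\theta(X)\in[0,\pi]$ be the angle at the origin between a vertex $X$ and $A_0$, measured in the $G$-invariant Euclidean structure. Between the endpoints of any edge of $\mathcal T^0$, $\theta$ changes by at most $2\pi/n$. Set $T_1:=ABC$, and let $T_2$ be its image under the rotation of angle $2\pi\lfloor n/2\rfloor/n$. We have $\theta\le\pi/n$ at the vertices of $T_1$, and $\theta\ge\pi-2\pi/n$ at those of $T_2$. Any path of edges joining the two triangles thus has length at least $(n-3)/2>2r$.

  Let $\mathcal T^1$, $\mathcal T^2$ and $\mathcal T^{12}$ be obtained by splitting, respectively, $T_1$, $T_2$, and both triangles at their barycentres. Such a split does not change the edge distances between existing vertices. Hence, no patch $\mathcal N_r(V)$ is affected by both splits, and \eqref{eq:local.formula} would imply
  \begin{equation}\label{eq:additivity}
    \dim\Spl(\mathcal T^0)-\dim\Spl(\mathcal T^1)-\dim\Spl(\mathcal T^2)+\dim\Spl(\mathcal T^{12})=0.
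  \end{equation}

  On the other hand, Lemma \ref{lem:propagation} applies to $\mathcal T^0$ and to the part of $c^0$ carried by the outward band. The corresponding linear form $\lambda$ is nonzero, since $\lambda(c^0)=1$. As $c^0_{AB}\neq0$, a weight $c\in K(\mathcal T^0)$ vanishes on the sides of $T_1$ if and only if $\lambda(c)=0$, and the same is true for $T_2$. By Lemma \ref{lem:split}, the three spaces $K(\mathcal T^1)$, $K(\mathcal T^2)$ and $K(\mathcal T^{12})$ are all isomorphic to $\Ker\lambda$, and have dimension $\dim K(\mathcal T^0)-1$. When \eqref{eq:dimension} is inserted into the left-hand side of \eqref{eq:additivity}, the vertex counts cancel and we obtain $1$. This contradiction proves the theorem.
\end{proof}

\section{Application to interpolation at the vertices}\label{sec:interpolation}

By \eqref{eq:dimension}, the dimension of $\Spl(\Th)$ is always more than twice the number of vertices. The vertex values can nevertheless be linearly dependent.

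\begin{theorem}[Failure of vertex interpolation]\label{th:interpolation}
  There is a mesh $\Th$ of a convex hexagon, with $36$ vertices having rational coordinates, and there are twelve distinct vertices $C_1,\dots,C_{12}$ of this mesh such that
  \[
  \sum_{j=1}^{12}(-1)^jq(C_j)=0\qquad\forall q\in\Spl(\Th).
  \]
  In particular, no function in $\Spl(\Th)$ equals $1$ at $C_1$ and $0$ at all the other vertices.
\end{theorem}

\begin{proof}
  i) \emph{The mesh}. Take $n=6$, $a=1$, $b=3$, and the points
  \[
  A=(1,0,22),\quad B=(0,1,11),\quad C=(1,1,25),\quad P=(1,0,11),\quad Q=(0,1,2).
  \]
  We use the images under $G$ of the triangles \eqref{eq:first.four} and of
  \begin{equation}\label{eq:outer.four}
    QPQ',\quad QPC,\quad QCC'',\quad PCC'.
  \end{equation}
  The nonzero Cartesian coordinates of $(A,C_x,P,Q_x)$ and of $(A_y,B,C_y,Q)$ are
  \[
  \tfrac1{22}<\tfrac3{50}<\tfrac1{11}<\tfrac14\qquad\text{and}\qquad\tfrac3{44}<\tfrac1{11}<\tfrac1{10}<\tfrac12.
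  \]
  Moreover, $C$ is interior to $ABQP$ because $z_A+z_B>z_C>z_P+z_Q$. By the argument of Section \ref{sec:bands}, these triangles form a conforming triangulation of the annulus between the hexagons with vertex sets $GA$ and $GQ$. Triangulating the inner hexagon by diagonals gives a mesh with $4\cdot6+12=36$ vertices.
  \medskip

  \noindent ii) \emph{The relation}. For the triangles \eqref{eq:first.four}, we have $(d_1,d_2,d_3,d_4)=(11,8,16,5)$ and $\phi=1$. Condition \eqref{eq:short.condition} holds, so Lemma \ref{lem:short} gives an odd weight $c^{\rm in}$ whose resultants vanish outside $GC$ and such that $F_C(c^{\rm in})=A-B$.

  The triangles \eqref{eq:outer.four} have the form \eqref{eq:first.four} once the two axes are exchanged, with $(Q,P,b,a)$ in place of $(A,B,a,b)$. We then have $(d_1,d_2,d_3,d_4)=(-7,-12,-40,-17)$ and $\phi=7/5$, and \eqref{eq:short.condition} holds again. After rescaling, Lemma \ref{lem:short} gives an odd weight $c^{\rm out}$ whose resultants vanish outside $GC$ and such that $F_C(c^{\rm out})=7Q-5P$.

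  For $c:=6c^{\rm in}+c^{\rm out}$, it follows that
  \[
  F_C(c)=6\,(1,-1,11)+(-5,7,-41)=(1,1,25)=C.
  \]
  Hence $F_{gC}(c)=\det(g)\,gC$ for all $g\in G$, and all the other resultants are zero. The twelve vectors $gC$ have the same third component, so \eqref{eq:value.relation} yields $\sum_{g\in G}\det(g)\,q(gC)=0$ for all $q\in\Spl(\Th)$. When the points of $GC$ are listed in their cyclic order around the origin, consecutive points differ by a reflection, and the signs $\det(g)$ alternate.
\end{proof}

\appendix

\section{Notation}\label{app:notation}

\begin{center}
  \renewcommand{\arraystretch}{1.2}
  \begin{tabular}{clc}
    \toprule
    \textbf{Symbol} & \textbf{Meaning} & \textbf{Definition}\\
    \midrule
    $\Nb$, $\Ni$, $\Ns$ & Numbers of boundary, interior and singular vertices & Section \ref{sec:introduction}\\
    $\delta(\Th)$ & Defect of the mesh & \eqref{eq:defect}\\
    $\alpha_{UV}$ & Coefficient of $U$ in the relation of the edge $UV$ & \eqref{eq:alpha}\\
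    $F_U(c)$ & Resultant of the weight $c$ at $U$ & \eqref{eq:resultant}\\
    $K(\Th)$ & Space of balanced weights & Section \ref{sec:weights}\\
    $X'$, $X''$ & Reflections of $X$ in the $x$-axis and the $y$-axis & \eqref{eq:reflections}\\
    $X_x$, $X_y$ & Midpoints of $XX'$ and $XX''$ & Section \ref{sec:bands}\\
    $F_U^+$ & Part of the resultant coming from the positive quadrant & Section \ref{sec:odd}\\
    $d_1,\dots,d_9$ & Signed determinants of the triangles of a band & \eqref{eq:d}\\
    \bottomrule
  \end{tabular}
\end{center}

\begin{thebibliography}{99}
\small

\bibitem{Alfeld}
P.~Alfeld. Bivariate spline spaces and minimal determining sets. \emph{J. Comput. Appl. Math.} 119 (2000), 13--27.

\bibitem{APS}
P.~Alfeld, B.~Piper, and L.~L. Schumaker. An explicit basis for $C^1$ quartic bivariate splines. \emph{SIAM J. Numer. Anal.} 24 (1987), 891--911.

\bibitem{Arnold.Hu}
D.~N. Arnold and K.~Hu. Complexes from complexes. \emph{Found. Comput. Math.} 21 (2021), 1739--1774.

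\bibitem{Billera}
L.~J. Billera. Homology of smooth splines: generic triangulations and a conjecture of Strang. \emph{Trans. Amer. Math. Soc.} 310 (1988), 325--340.

\bibitem{Cap.Hu}
A.~\v{C}ap and K.~Hu. BGG sequences with weak regularity and applications. \emph{Found. Comput. Math.} 24 (2024). arXiv:2203.01300.

\bibitem{DDHL1}
D.~A. Di Pietro, J.~Droniou, K.~Hu, and A.~Leroy. Design and homological analysis of twisted and BGG Stokes--de Rham complexes on polygonal meshes. arXiv:2507.17333.

\bibitem{DDHL2}
D.~A. Di Pietro, J.~Droniou, K.~Hu, and A.~Leroy. Analytical properties of polygonal Stokes and BGG Hessian complexes with application to Kirchhoff--Love plates. arXiv:2609.10150, 2026.

\bibitem{Fowler.Guest}
P.~W. Fowler and S.~D. Guest. A symmetry extension of Maxwell's rule for rigidity of frames. \emph{Int. J. Solids Struct.} 37 (2000), 1793--1804.

\bibitem{Lai.Schumaker}
M.-J. Lai and L.~L. Schumaker. \emph{Spline Functions on Triangulations}. Cambridge University Press, 2007.

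\bibitem{Morgan.Scott}
J.~Morgan and R.~Scott. A nodal basis for $C^1$ piecewise polynomials of degree $n\ge5$. \emph{Math. Comp.} 29 (1975), 736--740.

\bibitem{Nurnberger.Zeilfelder}
G.~N\"urnberger and F.~Zeilfelder. Developments in bivariate spline interpolation. \emph{J. Comput. Appl. Math.} 121 (2000), 125--152.

\bibitem{Ramshaw}
L.~Ramshaw. Blossoms are polar forms. \emph{Comput. Aided Geom. Design} 6 (1989), 323--358.

\bibitem{Schenck}
H.~Schenck. Algebraic methods in approximation theory. \emph{Comput. Aided Geom. Design} 45 (2016), 14--31.

\bibitem{SSY}
H.~Schenck, M.~Stillman, and B.~Yuan. A new bound for smooth spline spaces. \emph{J. Comb. Algebra} 4 (2020), 359--367.

\bibitem{Schumaker}
L.~L. Schumaker. On the dimension of spaces of piecewise polynomials in two variables. In: \emph{Multivariate Approximation Theory}. Birkh\"auser, 1979, 396--412.

\bibitem{Scott.Vogelius}
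L.~R. Scott and M.~Vogelius. Norm estimates for a maximal right inverse of the divergence operator in spaces of piecewise polynomials. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 19 (1985), 111--143.

\bibitem{Strang}
G.~Strang. Piecewise polynomials and the finite element method. \emph{Bull. Amer. Math. Soc.} 79 (1973), 1128--1137.

\bibitem{Whiteley}
W.~Whiteley. A matrix for splines. In: \emph{Progress in Approximation Theory}. Academic Press, 1991, 821--828.

\bibitem{Yuan.Stillman}
B.~Yuan and M.~Stillman. A counter-example to the Schenck--Stiller ``$2r+1$'' conjecture. \emph{Adv. in Appl. Math.} 110 (2019), 33--41.

\end{thebibliography}

\end{document}
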